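\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Map}{\operatorname{Map}}

\title{Holomorphic spheres and Segal's theorem for del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider holomorphic spheres in a complex del Pezzo surface of any degree, and show that they approximate continuous spheres in homotopy as their class moves away from the walls of the ample cone. In degrees one and two the multiple covers of curves of anticanonical degree at most two have to be discarded, and nothing else. This settles the Cohen--Jones--Segal conjecture in dimension two. As an application, we compute homotopy groups of spaces of rational curves.
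\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A long-standing problem in the topology of moduli spaces is to decide how well the holomorphic spheres in a projective manifold $X$ approximate the continuous ones. Segal \cite{Seg} proved that for $X=\p^n$ the based holomorphic maps of degree $e$ have the homotopy type of a component of $\Omega^2X$, in a range that grows with $e$. Results of this kind are known for flag manifolds \cite{Kir,BHMM} and toric varieties \cite{Gue}. The Cohen--Jones--Segal conjecture \cite{CJS}, in the form stated in \cite{DLTT,Tan}, predicts the same behaviour for sufficiently positive classes on a Fano manifold.

The difficulty is that one has little direct access to the space of holomorphic maps. The proofs above describe it by polynomials or labelled configurations, and such descriptions are rarely available. Even the case of surfaces has remained open. Das and Tosteson \cite{DT} proved the homological statement for the del Pezzo surface of degree five. Das, Lehmann, Tanimoto and Tosteson \cite{DLTT} proved it in degree four, on a dense open subcone of the ample cone. In another direction, the preprint \cite{Sta} compares the two spaces for all rationally connected varieties after \emph{stabilization}, where one may glue on arbitrarily many curves. In this paper the class is kept fixed.

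Let $S$ be a del Pezzo surface over $\C$. The surfaces of degree $8$ and $9$ are toric, so we assume that $K_S^2\leq 7$. A \emph{line} is a $(-1)$-curve, and the \emph{degree} of $\beta\in H_2(S,\mathbb Z)$ is $|\beta|=-K_S\cdot\beta$.

\begin{definition}
The \emph{depth} of $\beta$ is the minimum of $\beta\cdot E$ over all lines $E\subset S$.
\end{definition}

The lines span the effective cone, so depth measures the distance to the walls of the ample cone. Let $\Map_\beta$ and $\Mor_\beta$ be the spaces of continuous and of holomorphic maps $\p^1\to S$ of class $\beta$.

\begin{definition}
We write $\Mor^\circ_\beta\subset\Mor_\beta$ for the open set of maps whose image is a curve of degree at least $3$. For a finite set $Z\subset\p^1$ and $y\in S^Z$, the notation $\Map_\beta(y)$, $\Mor_\beta(y)$, $\Mor^\circ_\beta(y)$ indicates the condition $f|_Z=y$.
\end{definition}

For ample $\beta$ we have $\Mor^\circ_\beta=\Mor_\beta$ unless $K_S^2\leq2$ and $\beta$ is a multiple of $-K_S$. In that case the discarded maps can form connected components of their own; see Section \ref{covers}.

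\subsection{Homotopy theoretic results}
A map is \emph{$d$-connected} if it induces a bijection on $\pi_i$ for $i<d$ and a surjection on $\pi_d$.

\begin{theorem}\label{main}
For all $d,n\geq0$ there is an $N$ with the following property. If $\beta$ has depth at least $N$, then for every $Z\subset\p^1$ with at most $n$ points and every $y\in S^Z$ the inclusion
$$\Mor^\circ_\beta(y)\longrightarrow\Map_\beta(y)$$
is $d$-connected.
\end{theorem}

The case $n=1$ is the conjecture, in its homotopy form and for every base point. The theorem covers degrees one, two and three, and it omits no direction in the ample cone. Our $N$ is not effective, whereas \cite{DT,DLTT} obtain linear ranges in the cases they treat.

We argue by induction on $d$. The main step shows that any failure of $d$-connectedness in a deep class comes from a smaller class, by gluing on a curve of our choice. For this we force many bubbles to form, using the Lefschetz hyperplane theorem, and show that one of them can always be detached. It follows that the theorem for a single deep class implies it for all deeper ones. One such class is then supplied by a stabilization argument.

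Several ingredients have precedents. Jun Li \cite{Li} used the Lefschetz theorem to push low-dimensional cycles towards the boundary of moduli spaces of sheaves. Our compactification is the projectivization of a zastava space in the sense of \cite{FM}. Lemma \ref{codim} is an elementary instance of the principle of \cite{LRT}, and Section \ref{shrink} uses sprays as in Gromov's Oka theory \cite{Gro}. Section \ref{correct} follows the grafting idea of Taubes \cite{Tau} and Donaldson \cite{Don}, which was applied to holomorphic maps in \cite{Gou}; see also \cite{DGX}. That section is a version, with marked points, of the stabilized comparison studied in \cite{Sta}. We prove it in the form we need, and claim no novelty for the stabilized statement.

\subsection{Outline}
Section \ref{curves} collects facts about rational curves, and Section \ref{notions} sets up the homotopy theory. Section \ref{break} contains the main step, and Section \ref{correct} the stabilization argument. We prove Theorem \ref{main} in Section \ref{proof} and give applications in Section \ref{appl}.

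\section{Rational curves on del Pezzo surfaces}\label{curves}

``For deep $\beta$'' means that the depth exceeds a constant which depends only on $S$ and on the integers fixed in the statement. Deep classes have large degree. Put $T=TS$. A map $f:\p^1\to S$ is \emph{$r$-free} if both summands of $f^*T$ have degree at least $r$. It is \emph{free} if it is $0$-free and \emph{very free} if it is $1$-free. Constant maps are free. We use the following facts; for the first two see \cite[II.3]{Kol} and \cite[\S3.B]{HM}.

\begin{itemize}
\item[(R1)] At a free map, $\Mor_\beta$ is smooth of dimension $|\beta|+2$. At an $r$-free map, evaluation at $r+1$ points is a submersion. Conversely, a map taking very general values at $r+1$ given points is $r$-free.
\item[(R2)] In each degree, only finitely many curves are images of non-free maps. A nonconstant free map has degree $e\geq2$, and the images of such maps depend on at most $e-1$ parameters. They depend on at most $e-2$ if the maps are not immersions, or if they pass through a given point.
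\item[(R3)] The nef cone is spanned by the classes of conic fibrations and the pull-backs of lines under birational morphisms $S\to\p^2$. These classes generate $H_2(S,\mathbb Z)$, so the monoid they generate contains every deep class. A chain of free curves with a very free component smooths to a very free curve. Hence every deep class contains very free maps.
\item[(R4)] For deep $\beta$ the very free maps of class $\beta$ form an irreducible variety.
\end{itemize}

For (R4), only one component of $\Mor_\beta$ generically consists of free maps that are birational onto their image. This is due to Testa \cite{Tes}, and to \cite[Theorem 1.6]{BLRT} for arbitrary surfaces of degree one. Multiple covers of curves of degree at least $3$ have too few parameters to form a component, and covers of curves of degree at most $2$ are not very free.

\begin{lemma}\label{codim}
Fix $r,c\geq 0$. For deep $\beta$, the maps in $\Mor^\circ_\beta$ that are not $r$-free form a set of dimension at most $|\beta|-c$.
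\end{lemma}

\begin{proof}
Suppose not. Fixing the values at $r$ points, we obtain an irreducible family of such maps of dimension $m>|\beta|-c-2r$. One summand of $f^*T$ has degree less than $r$, so all sections vanishing at $r$ points lie in the other. The graphs of the maps in the family therefore sweep out a surface $\Sigma\subset\p^1\times S$.

On a resolution of $\Sigma$, a general graph is a section $C$ over $\p^1$ that moves with $m$ parameters. Thus $C^2\geq m-1>0$, the surface is rational, and $h^0(C)\geq m+1$. A general fibre $F$ has $C\cdot F=1$, so it is rational and $h^0(F,\mc O(C))=2$. Hence $C-\lfloor m/2\rfloor F$ is effective, and
$$\beta=\lfloor m/2\rfloor\gamma+\delta,$$
where $\delta$ is effective and $\gamma$ is the class of a general fibre $\Sigma_z\subset S$.

If $\Sigma_z$ is independent of $z$, then $|\gamma|\geq3$ by the definition of $\Mor^\circ_\beta$. Otherwise $|\gamma|\geq2$. Since $|\beta|$ is large, $\Sigma_z$ must move, $|\gamma|=2$, and $|\delta|\leq c+2r$. So $\delta$ lies in a finite set, and as $\beta$ is deep, $\gamma$ is ample.

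Now $\gamma^2$ is even, and $\gamma^2K_S^2\leq4$ by the Hodge index theorem. If $K_S^2=1$ and $\gamma^2=2$, then $\gamma+K_S$ is the class of a line orthogonal to $\gamma$. This leaves $K_S^2=2$, $\gamma=-K_S$ and $K_S^2=1$, $\gamma=-2K_S$. In these cases $|\gamma|$ makes $S$ a double cover of a plane or a quadric cone. The branch curve $B$ is a smooth canonical curve of genus $3$ or $4$.

The curve $\Sigma_z$ covers a hyperplane section $H_z\cong\p^1$. Since it is irreducible and rational, $H_z\cdot B=2D_z+D'_z$ with $\deg D'_z=2$ and $\deg D_z\leq2$. As $B$ is not hyperelliptic, neither $B$ nor $\operatorname{Sym}^2B$ contains a rational curve. So $D_z$, $D'_z$ and $H_z$ do not depend on $z\in\p^1$, a contradiction.
\end{proof}

Call $f\in\Mor^\circ_\beta(y)$ \emph{regular} if $H^1(f^*T(-Z))=0$. The regular maps form a smooth variety $U_\beta(y)$ of dimension $|\beta|+2-2|Z|$. When $|Z|\geq 2$, the vanishing of $H^1$ already implies $f\in\Mor^\circ_\beta$.

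\begin{corollary}\label{discard}
Fix $d$, $r$ and $|Z|$. For deep $\beta$, the inclusion of the $r$-free maps into $\Mor^\circ_\beta(y)$ is $d$-connected. The same holds for the regular maps.
\end{corollary}

\begin{proof}
By Lemma \ref{codim}, $\Mor^\circ_\beta(y)$ has the expected dimension $D$, so it is a local complete intersection. For such a space, the inclusion of the complement of a closed subvariety of dimension $a$ is $(D-a-1)$-connected \cite{HL}.
\end{proof}

We shall usually have $Z=Z_0\sqcup G$, with arbitrary values $y_0$ on $Z_0$ and \emph{generic} values on $G\neq\emptyset$. This means a generic point of $S^G$ over a countable field of definition for all the other data. By generic smoothness, every $f\in\Mor_\beta(y)$ then has $H^1(f^*T(-Z))=0$.

Finally, we recall the Lefschetz theorem of Goresky and MacPherson.

\begin{theorem}[{\cite[Part II, \S1.2]{GM}}]\label{lef}
Let $X$ be a smooth variety of pure dimension $D$, and let $\pi:X\to\p^N$ be a morphism whose fibres have dimension at most $D-\rho$. For a general linear subspace $H$ of codimension $k\leq\rho$, the inclusion $\pi^{-1}(H)\to X$ is $(\rho-k)$-connected.
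\end{theorem}

\section{Basic homotopy theoretic notions}\label{notions}

Fix $d\geq0$. A \emph{pair} $(M,U)$ is a map $U\to M$ of spaces of CW type, regarded as a cofibration. Maps of pairs commute up to a given homotopy, and every pair counts as $(-1)$-connected. The pairs of interest are
$$\mc P_\beta(y)=(\Map_\beta(y),U_\beta(y)).$$

\subsection{Generating families}

\begin{definition}
A map $(M',U')\to(M,U)$ is \emph{null} if, for every CW pair of relative dimension at most $d$ mapping to $(M',U')$, the composite can be compressed into $U$. A family of maps $\varphi_\alpha$ with target $(M,U)$ \emph{generates} if a map $\psi$ out of $(M,U)$ is null whenever all the $\psi\varphi_\alpha$ are null.
\end{definition}

The following properties are immediate.

\begin{itemize}
\item[(P1)] A pair generated by null maps is $d$-connected. Every map out of a $d$-connected pair is null.
\item[(P2)] Generation is transitive. If each member of a generating family factors, up to homotopy, through a member of a second family, then the second family generates.
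\item[(P3)] Pairs $(M_\alpha,U_\alpha)$ generate if $M$ is obtained from the homotopy pushout $U\cup\bigcup_\alpha M_\alpha$ by attaching cells of dimension greater than $d$. In particular $(M',U')$ generates if $M'\to M$ and $U'\to U$ are $d$-connected.
\end{itemize}

\begin{lemma}\label{fibres}
Let $B$ be a smooth connected variety, $M\to B$ a fibre bundle, $U\to B$ a smooth morphism, and $U\to M$ a map over $B$. Suppose that every fibre $(M_b,U_b)$ is $(d-1)$-connected. Then $(M,U)$ is $(d-1)$-connected, and it is generated by a general fibre.
\end{lemma}

\begin{proof}
By \cite[Corollaire 5.1]{Ver}, $B$ has a finite stratification by smooth subvarieties over each of which $U$ is a fibre bundle. Over a stratum, $M$ is therefore obtained from $U$ by attaching cells of dimension at least $d$. Give the open stratum a cell structure, up to homotopy, with a single vertex $b$. All the $d$-cells over it then lie in $M_b$.

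Now add the other strata one at a time. Since $U\to B$ is a submersion, adding a stratum of real codimension $e\geq2$ attaches the pull-back of its normal disc bundle along the sphere bundle, both in $U$ and in $M$. This contributes only relative cells of dimension at least $d+e$. Apply (P3).
\end{proof}

\subsection{Attaching trees}
Let $|Z|\geq2$. A \emph{tree} is a stable map $\tau$ of genus zero to $S$, with two marked points $0,\infty$, all of whose components are free. We call $\tau(0)$ and $\tau(\infty)$ its \emph{initial} and \emph{final} values. Let $b$ be its class. Suppose that $y,y'\in S^Z$ agree away from one point $z$, where $y'_z=\tau(0)$ and $y_z=\tau(\infty)$. We can attach $\tau$ at $z$ to any $f\in\Map_{\beta-b}(y')$, and use $\infty$ as the new marked point.

If $f$ is regular, then so is the resulting nodal map: the pull-back of $T$, twisted down by the marked points, has no $H^1$. Near a regular nodal map, the space of stable maps with prescribed values is smooth, and the smoothing parameters of the nodes are part of a coordinate system. A compact family can thus be smoothed, uniquely up to homotopy once the arguments of these parameters are chosen. The result is $C^0$-close to the usual pregluing, which is defined for continuous maps as well. Since a variety has the homotopy type of a finite complex, we obtain
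$$\tau_*:\mc P_{\beta-b}(y')\longrightarrow\mc P_\beta(y),$$
which is a homotopy equivalence on the spaces of continuous maps.

For fixed $y_0$, let $O_\beta\subset S^G$ be a dense Zariski open set over which the spaces $U_\beta(y)$ form a fibre bundle. The construction has two properties.

\begin{itemize}
\item[(G1)] Concatenation of trees corresponds to composition. Trees at different points commute.
\item[(G2)] Let $\tau_t$ be a path of trees at a point of $G$, along which nodes may appear or be smoothed. Suppose that $y'(t)$ stays in $O_{\beta-b}$ and $y(t)$ stays in $O_\beta$. Then $(\tau_0)_*$ and $(\tau_1)_*$ agree up to parallel transport in the source and target.
\end{itemize}

\section{Breaking off teeth}\label{break}

Let $\mathrm H(d)$ be the statement that for each $n$ and for deep $\beta$, the pair $\mc P_\beta(y)$ is $d$-connected for all $Z$ with $|Z|\leq n$ and all $y\in S^Z$. Throughout this section we assume $\mathrm H(d-1)$, and $y$ has generic values on $G$. Put
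$$s=|Z_0|,\qquad c=d+2s+2,\qquad k=c+1 .$$

A \emph{tooth} is an immersion $\tau:\p^1\to S$ of degree $2$, $3$ or $4$. An \emph{option} is either a line $E$ or the symbol $\mathrm{vf}$. A tooth is \emph{admissible} for $E$ if $[\tau]\cdot E>0$, and for $\mathrm{vf}$ if it has degree at least $3$. Teeth are free, and those admissible for $\mathrm{vf}$ are very free.

\begin{proposition}\label{teeth}
Let $G=\{\infty\}\sqcup I\sqcup A$ with $|I|=k$ and $|A|\geq6k$, and choose an option. For deep $\beta$, the pair $\mc P_\beta(y)$ is generated by the maps $\tau_*$, where $\tau$ is a very general admissible tooth with final value $y_i$, attached at a point $z_i$ of $I$.
\end{proposition}

The proof occupies the next four subsections. We abbreviate $\mc P_\beta(y)=(M,U)$, and put $n=|I|+|A|$ and $D=\dim U=|\beta|-2n-2s$.

\subsection{A sequence of slices}
We first construct smooth subvarieties $V_\nu\subset U$ of dimension $D-gk$, where $g$ is $1$ or $2$, such that each $(M,V_\nu)$ generates $(M,U)$.

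For the option $E$, put $g=1$. Let $P_f$ be the monic polynomial with divisor $f^*E$. Restrict to $r$-free maps with $r=|Z|+k+d$, as Corollary \ref{discard} allows. The differential of $f\mapsto[P_f]\in\p^{\beta\cdot E}$ is induced by the sheaf map
$$f^*T(-Z)\to f^*\mc O(E)|_{f^*E},$$
whose image has length at least $\beta\cdot E-s$. By $r$-freeness, global sections surject onto any quotient of this image of length $k+d$. So the differential has rank at least $k+d$. Choose general linear subspaces $H_\nu$ of codimension $k$ that converge to $\{P:P(z_i)=0\text{ for }i\in I\}$, and let $V_\nu$ be the preimage of $H_\nu$. Theorem \ref{lef} and (P3) show that $(M,V_\nu)$ generates.

For the option $\mathrm{vf}$, put $g=2$. Choose new points $z_{i\nu}\to z_i$ and further generic values $\hat y_i$, for $i\in I$. Let $V_\nu$ be defined by $f(z_{i\nu})=\hat y_i$. Lemma \ref{fibres}, applied to evaluation at the new points, shows together with $\mathrm H(d-1)$, Corollary \ref{discard} and (P2) that $(M,V_\nu)$ generates.

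Next we cut down further. Embed $S$ in a projective space so that $y_\infty=(1:\dots:1)$. Every $f\in U$ is then given by monic polynomials of a common degree $m$. Their coefficients embed $U$ in an affine space. We compactify it to a weighted projective space, giving the coefficients of $z^{m-j}$ the weight $j$, and embed the result in some $\p^N$. Let $L\subset\p^N$ be a very general linear subspace of codimension $D-gk-d$, and put
$$W_\nu=V_\nu\cap L .$$
By Theorem \ref{lef}, each $(M,W_\nu)$ generates $(M,U)$.

\subsection{Limits}
Suppose that a subsequence of maps $f_\nu\in W_\nu$ converges as stable maps to $\p^1\times S$, with the points $z_{i\nu}$ marked if $g=2$. The limit consists of a main component $f_1:\p^1\to S$, of class $\beta_1$, with bubble trees attached. For $j\in G$ let $b_j$ be the class of the bubble tree at $z_j$, with $b_j=0$ if there is none.

\begin{lemma}\label{limits}
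We have $b_j=0$ for some $j\in A$, and $b_i\neq0$ for every $i\in I$. For some $i\in I$, the bubble tree at $z_i$ is a single admissible tooth of degree $g+1$ or $g+2$.
\end{lemma}

\begin{proof}
There are finitely many combinatorial types of limits. For each type that occurs, the possible limit points in $\p^N$ lie in a constructible set that is independent of $L$. This set must have dimension at least $D-gk-d$, since otherwise $L$ would miss it. We now bound its dimension from above. All sums run over $j\in I\cup A$, and we put
$$l=|\beta|-|\beta_1|-\sum|b_j|.$$

Suppose first that the coefficients of $f_\nu$ stay bounded. Then $b_\infty=0$, and the limiting polynomials are those of $f_1$ times a common factor. The roots of this factor are attaching points of nonconstant bubble trees, and at most $l$ of them lie outside $I\cup A$. So the dimension is at most $q+l$, where $q$ is the dimension of the set of possible $f_1$.

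If the coefficients are unbounded, rescale $z$ so that the largest root has modulus one. The limiting polynomials define a map $f_0$ with $f_0(\infty)=y_\infty$, together with a common factor. This $f_0$ is free, so it depends on $|f_0|$ parameters. Both $f_0$ and the bubbles at the nonzero roots of the common factor are parts of the bubble tree at $\infty$. So the dimension is at most $|b_\infty|\leq l$. In both cases
\begin{equation}\label{budget}
|\beta_1|+\sum|b_j|\leq q+2n+2s+gk+d,
\end{equation}
and the term $q$ can be omitted if $b_\infty\neq0$.

The bubble tree at $z_j$ joins $f_1(z_j)$ to one generic point, or to two if $g=2$ and $j\in I$. Let $a_j$ be the number of parameters on which these generic points can depend when $f_1(z_j)$ is given. We bound $a_j$ using (R2).
\begin{itemize}
\item For one point, $a_j=0$ if $b_j=0$, and otherwise $|b_j|\geq2$. We have $a_j\leq1$ if $|b_j|=2$, and always $a_j\leq2$. Hence $|b_j|-a_j\geq1$ whenever $b_j\neq0$.
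\item For two points, $|b_j|\geq3$. If $|b_j|=3$, the image is a single free curve and $a_j\leq3$. Always $a_j\leq4$. Hence $|b_j|-a_j\geq0$.
\end{itemize}

\emph{The map $f_1$ is free.} Otherwise every $b_j$ with $j\in G$ is nonzero. Moreover $f_1$ covers one of finitely many curves, so it depends on at most $2|\beta_1|+1$ parameters. Let $n_2$ be the number of $j\in A$ with $|b_j|=2$. The values at these points are generic, so $2n_2\leq2|\beta_1|+1+n_2$. Therefore
$$|\beta_1|+\sum|b_j|\geq|\beta_1|+2n+|A|-n_2\geq2n+\tfrac12(|A|-1)>2n+3k-1 .$$
This contradicts \eqref{budget} without the term $q$.

\emph{Few points of $A$ carry bubbles.} The map $f_1$ and the $n+(g-1)k$ generic values together depend on at most $|\beta_1|+2+\sum a_j$ parameters. Thus
$$q\leq|\beta_1|+2+\sum a_j-2n-2(g-1)k,$$
and \eqref{budget} becomes
\begin{equation}\label{cost}
\sum(|b_j|-a_j)\leq(2-g)k+c .
\end{equation}
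If $g=1$, then by the choice of $H_\nu$ and Hurwitz's theorem, points of $f_\nu^{-1}(E)$ converge to every $z_i$ with $i\in I$. Since $y_i\notin E$, we have $b_i\neq0$, and the bubble tree meets $E$. So for either value of $g$, every $i\in I$ has $b_i\neq0$ and contributes at least $2-g$ to \eqref{cost}. It follows that at most $c$ points of $A$ have $b_j\neq0$. Then $f_1$ takes generic values at $k$ or more points, and it is $(k-1)$-free.

\emph{Some bubble tree is a tooth.} Evaluation at $I$ is now a submersion on the space of possible $f_1$. So \eqref{cost} remains valid if, for $i\in I$, we replace $a_i$ by $\dim R_i-2$. Here $R_i\subset S^{1+g}$ is the set of tuples, consisting of an attaching point and $g$ values, that are realized by bubble trees of the given type. Put $e=|b_i|$. By (R2), $\dim R_i\leq e+g$. We claim that the inequality is strict unless the bubble tree is a single immersed curve of degree at most $g+2$.

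If there are several nonconstant components, or one that is not a free immersion, then the image depends on at most $e-2$ parameters. Each of the $1+g$ points adds at most one more. If there is one immersed component and some constant ones, then two of the $1+g$ points coincide. If $e\geq g+3$, then $\dim R_i\leq2+2g<e+g$. This proves the claim.

Every $i\in I$ thus contributes at least $2-g$ to \eqref{cost}, and it contributes at least $3-g$ unless its bubble tree is a single tooth of degree $g+1$ or $g+2$. Since $k>c$, such a tooth exists. It is admissible, because it meets $E$ if $g=1$ and has degree at least $3$ if $g=2$.
\end{proof}

\subsection{Shrinking the teeth}\label{shrink}
Let $\overline U$ be the space of stable maps with values $y$ whose only bubbles are admissible teeth, at most one at each point of $I$, each carrying its marked point. The main component of such a map takes generic values on $A$, so it is regular with respect to $Z_0$. The corresponding space with values prescribed only on $Z_0$ is therefore smooth at these maps, with normal crossing boundary. The generic values on $G$ are transverse to all its strata, so the same holds for $\overline U$.

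Let $\widetilde U$ be the real oriented blow-up of $\overline U$ along its boundary. This is a manifold with corners whose interior is $U$.

\begin{lemma}\label{push}
For large $\nu$, the inclusion $W_\nu\to\widetilde U$ is homotopic to a map into $\partial\widetilde U$.
\end{lemma}

The limits in Lemma \ref{limits} may have other bubbles, over which we have no control. We use a spray to deform the maps without having to examine these bubbles.

\begin{proof}
\emph{Step 1: a spray.} Let $X$ be the variety of maps of class $\beta$ that have values $y_0$ on $Z_0$ and are regular for $Z$. If $g=2$, we also include $k$ additional marked points, which are free to move. Choose a smooth compactification $\widetilde X$, with normal crossing boundary, that maps to the space of stable maps. Evaluation at the points of $G$ and at the additional points extends to $\widetilde X$.

Let $\widetilde X_y$ be the fibre over our generic values. It is compact and contains every $W_\nu$. Along it, evaluation is a submersion on every boundary stratum. So near each point of $\widetilde X_y$ there are coordinates in which the boundary is a union of coordinate hyperplanes and evaluation is the projection onto some of the other coordinates.

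Translation in these coordinates moves the values on $A$ by a vector $w\in(\C^2)^A$, in fixed charts of $S$, and preserves the other values. Compose finitely many such translations, by the vectors $\lambda_1(x)w,\lambda_2(x)w,\dots$ for a partition of unity $(\lambda_j)$ on $\widetilde X_y$. For small $w$ this gives a continuous map
$$(x,w)\mapsto x_w\in\widetilde X,\qquad x\in\widetilde X_y,$$
which is holomorphic in $w$ and has $x_0=x$. It moves the values on $A$ by $w$, fixes the other values, and preserves $X$ and each boundary component. Write $F(x,w,z)$ for the value at $z$ of the main component of $x_w$.

Let $\Lambda\subset\widetilde X_y$ be the compact set of limit points of the sets $W_\nu$. For $x\in\Lambda$, the derivative $\partial_wF(x,0,z)$ is holomorphic in $z$ away from the bubbles. It is surjective at a point of $A$ with no bubble, and hence for all $z$ outside a discrete set.

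\emph{Step 2: coordinates near a tooth.} Consider a tooth of degree $e$ at $z_i$, as in Lemma \ref{limits}. Let $\Omega$ be the space of immersed curves of its class that pass through the first $e-2$ of the points $y_i,\hat y_i$. The normal bundle, twisted down by these points, is trivial. So $\Omega$ is a smooth curve. If $e=2$, we replace $\Omega$ by a small disc around the tooth.

If $e>2$, then $\Omega$ has no compact component. Such a component would give a ruled surface dominating $S$ with a contracted section, which forces $S$ to have Picard number one. In all cases we can therefore trivialize the universal curve. We obtain a holomorphic map $\Psi:\Omega\times\p^1\to S$, in coordinates $(u,v)$, with the marked point over $y_i$ at $v=\infty$. It induces a local biholomorphism to the blow-up of $S$ at the $e-2$ points.

Take $x\in X$ close to the limit, and $w$ small. On a small disc around $z_i$, the map $F(x,w,\cdot)$ passes through these $e-2$ points, so it lifts to a map $(u,v)$. The function $v$ has a single pole, which is simple and lies at $z_i$. Let $\alpha(x_w)$ be its residue. For $0\leq\sigma\leq1$ put
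$$F^\sigma(x,w,z)=\Psi\Big(u,\;v-\frac{\sigma\,\alpha(x_w)}{z-z_i}\Big).$$
For $\sigma<1$ this map still sends $z_i$ to $y_i$. As $\sigma\to1$, an admissible tooth bubbles off, and the argument of its smoothing parameter stays constant.

The function $\alpha$ is a contour integral, so it extends holomorphically to $\widetilde X$ near the limit. It vanishes on $\Lambda$ and nowhere on $X$. Its zero set is therefore a union of boundary components, which the spray preserves. Hence $\alpha(x_w)\to0$ as $x\to\Lambda$, \emph{uniformly in $w$}.

\emph{Step 3: the deformation.} Cover $\Lambda$ by finitely many open sets $N_a$, each equipped with the following data, valid for all $w$ in a fixed small ball:
\begin{itemize}
\item a disc $\Delta_a$ around some $z_i$, containing no other point of $Z$, on which Step 2 applies;
\item a function $\chi_a:\p^1\to[0,1]$, supported in $\Delta_a$ and equal to $1$ near $z_i$, such that $\partial_wF$ is uniformly surjective on the support of $d\chi_a$.
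\end{itemize}
Near a point of $\Lambda$ the lift $(u,v)$ is determined by the tooth. So the lifts agree on overlaps once $x$ is close to $\Lambda$. Choose continuous functions $\phi_a$, with values in $[0,1]$ and compact support in $N_a$, such that $\max_a\phi_a=1$ near $\Lambda$. For $x\in W_\nu$ put
$$\theta(z)=1-\prod_a\big(1-\phi_a(x)\chi_a(z)\big).$$

For $0\leq t\leq1$ we seek a function $w:\p^1\to(\C^2)^A$, whose $j$th component vanishes at $z_j$, such that
$$f^t(z)=F^{t\theta(z)}(x,w(z),z)$$
is holomorphic. Here $F^0=F$. It suffices to solve
$$\bar\partial w=-t\,(\partial_wF^\sigma)^{+}\,\partial_\sigma F^\sigma\;\bar\partial\theta,\qquad\sigma=t\theta(z),$$
where $(\;)^+$ denotes the orthogonal right inverse. The right side is supported on the supports of the $d\chi_a$ with $\phi_a(x)>0$. Its size and its Lipschitz constant in $w$ are bounded by a multiple of $\sup|\alpha|$. For large $\nu$, the Cauchy transform and the contraction principle give a unique small solution, depending continuously on $(x,t)$.

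We have $f^0=x$. For $t<1$ the map $f^t$ has values $y$, so it lies in $U$. As $t\to1$, it converges in $\widetilde U$ to a map with a tooth at each $z_i$ where $\theta(z_i)=1$. There is at least one such point.
\end{proof}

\subsection{Proof of Proposition \ref{teeth}}
Identify $\widetilde U$ with $U$ up to homotopy. By Lemma \ref{push} and (P2), the pair $(M,\partial\widetilde U)$ generates $(M,U)$.

Let $\mc T_i$ be the smooth, nonempty variety of admissible teeth with final value $y_i$. Up to homotopy it parametrizes an unparametrized tooth with two marked points, together with an argument for the smoothing parameter. For $\emptyset\neq J\subset I$, let $\partial_J$ be the closed face of $\widetilde U$ on which there are teeth at all points of $J$. It maps to $\mc T_J=\prod_{i\in J}\mc T_i$. Taking homotopy colimits over $J$, the maps $\partial_J\to M\times\mc T_J$ give
$$\partial\widetilde U\longrightarrow M\times\mc J,$$
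where $\mc J$ is the join of the $k$ spaces $\mc T_i$. The join is $(k-2)$-connected, so $(M\times\mc J,\partial\widetilde U)$ generates $(M,\partial\widetilde U)$.

The face $\partial_J$ is homotopy equivalent to its interior. By Lemma \ref{codim} we may also delete the points whose main component is not regular. The fibre of $(M\times\mc T_J,\partial_J)$ over $(\tau_i)\in\mc T_J$ is then identified, by pregluing, with $\mc P_{\beta-\sum[\tau_i]}(y')$. Here $y'$ is obtained from $y$ by substituting the initial values of the teeth. These fibres are $(d-1)$-connected by $\mathrm H(d-1)$. By Lemma \ref{fibres}, $(M\times\mc T_J,\partial_J)$ is $(d-1)$-connected and is generated by very general fibres, one over each component of $\mc T_J$.

In the homotopy colimit, the term indexed by $J$ contributes relative cells of dimension at least $d+|J|-1$. By (P3), the terms with $|J|=1$ generate. Their fibres map to $(M,U)$ by the maps $\tau_*$. \qed

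\subsection{Prescribing the class}
Proposition \ref{teeth} does not let us choose the tooth. We regain this freedom by iterating it. Let $\Gamma$ be a finite set of classes. For each $\gamma\in\Gamma$, fix an irreducible component $\mc F_\gamma$ of the space of free maps of class $\gamma$.

\begin{proposition}\label{divide}
For a suitable value of $|G|$, depending only on $S,\Gamma,d,s$, the following holds for deep $\beta$ and every $\gamma\in\Gamma$. The pair $\mc P_\beta(y)$ is generated by the maps $\tau_*$, where $\tau\in\mc F_\gamma$ is very general with the required final value and is attached at a point of $G$.
\end{proposition}

\begin{proof}
Choose $N_1$ such that every class $b$ of depth at least $N_1$ satisfies (R4), and $b-\gamma$ contains very free maps for all $\gamma\in\Gamma$. Make a list of options consisting of $\mathrm{vf}$ and $N_1$ copies of each line, and let $N_2$ be its length. Take $|G|=(N_2+6)k+1$. Select $N_2k$ points of $G\setminus\{\infty\}$ and give each of them level $0$.

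As long as no point has level $N_2$, some level $j$ contains $k$ points. Apply Proposition \ref{teeth} to these points and the $(j+1)$st option. For each resulting generator, raise the level of the point where its tooth is attached. The source of the generator again has generic values, so we may continue with it. The process ends after at most $N_2^2k$ steps.

By (P2) and (G1), $\mc P_\beta(y)$ is generated by maps $\tau_*$, where $\tau$ is a chain at a single point $z$ that contains a tooth for every option on the list. Such a chain has a very free component, and its class $b$ has depth at least $N_1$.

Thus $\tau$ smooths to a very free map of class $b$. So does a chain $\tau'$ consisting of a very free curve of class $b-\gamma$ followed by a member of $\mc F_\gamma$. By (R4), $\tau$ and $\tau'$ are joined by a path. We may choose $\tau'$ and the path so that the end values stay in any given Zariski open sets containing those of $\tau$. In particular we can arrange that (G2) applies.

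Consider the members of $\mc F_\gamma$ whose initial value gives a point of $O_{\beta-\gamma}$. By \cite{Ver}, the final value makes them a fibre bundle over an open subset of $S$ containing the generic point $y_z$. Keep the final values of our path in this subset, and lift the path backwards. This carries the last component of $\tau'$ to a member of $\mc F_\gamma$ with final value $y_z$, which we perturb to be very general. By (G1) and (G2), $\tau_*$ factors through the map defined by this member.
\end{proof}

\section{Correcting continuous maps}\label{correct}

This section does not use the induction hypothesis.

\begin{proposition}\label{kill}
Let $|Z|\geq2$, $y\in S^Z$ and $z\in Z$. For every $\beta$ there is a tree $\tau$ at $z$, with both end values equal to $y_z$, such that $\tau_*:\mc P_\beta(y)\to\mc P_{\beta+[\tau]}(y)$ is null.
\end{proposition}

\begin{proof}
Move the given point to $\infty$. The spaces involved have CW models with finite skeleta. So it suffices to treat one family $f_p$, parametrized by a finite polyhedral pair $(P,P_0)$, with $f_p\in U_\beta(y)$ for $p\in P_0$. After a homotopy, we may assume that the $f_p$ are smooth, and holomorphic near $Z$. Let $C\subset\C\setminus Z$ be a nonempty compact set containing the supports of all the $\bar\partial f_p$ in its interior.

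\emph{Step 1: a supply of curves.} Write $S$ as a blow-up of $\p^2$, with exceptional curves $E_j$ and hyperplane class $H$. Let $\mc F$ be the space of free maps of class $eH-\sum E_j$, for large $e$. Such a map is a plane curve passing once through each centre. Once the parameter values at which this happens are fixed, the conditions on the curve are linear, and so is the condition $\tau(0)=x$. For large $e$ these conditions are independent, and they leave the jets at a further point unconstrained.

It follows that $\tau\mapsto\tau(0)$ is a submersion $\mc F\to S$ with nonempty irreducible fibres, and that the vectors $\tau'(0)$ along a fibre span the tangent space. In particular, every path in $S$ lifts to $\mc F$ with prescribed starting point.

For each $(p_0,w_0)\in P\times C$, choose two local holomorphic sections $\Phi(x,\zeta)$ of this submersion near $f_{p_0}(w_0)$, with independent vector fields $\partial_\zeta\Phi(x,0)$. Rescaling $\zeta$ by $\pm1$ and $\pm i$ gives eight sections. Their vector fields have sum zero, and every tangent vector is a nonnegative combination of them.

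For each of these sections, lift the path $t\mapsto f_{p_0}(w_0+it)$, $t\in[0,\infty]$, starting at $\Phi$. Extend the lift to a continuous family $\Theta(t,x)\in\mc F$, defined for $x$ near the path, with initial value $x$ and with $\Theta(0,x)=\Phi(x,\cdot)$.

By compactness we obtain finitely many open boxes $P_a\times D_a$ covering $P\times C$, in groups of eight, with data $\Phi_a$, $\Theta_a$ and $v_a=\partial_\zeta\Phi_a(\cdot,0)$. For $(p,w)$ in a box, $f_p(w+it)$ lies well inside the domain of $\Theta_a(t,\cdot)$. A partition of unity gives
$$\frac{\partial f_p}{\partial\bar z}=\sum_a\rho_a(p,z)\,v_a(f_p),$$
where $\rho_a\geq0$ is continuous, compactly supported in $P_a\times D_a$, and zero for $p\in P_0$. By adding the same function to all eight coefficients in a group, we arrange the following. For each $p\notin P_0$, the coefficients of some group are all positive on an open set.

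\emph{Step 2: the limiting equation.} Choose a smooth exponential map for $S$ that is holomorphic on each tangent space. For a section $\xi$ of $f_p^*T$ vanishing on $Z$, put $q=\exp_{f_p}\xi$. Consider
\begin{equation}\label{limiteq}
\frac{\partial q}{\partial\bar z}=\sum_a\rho_a\,(1+\eta_a)\,v_a(q),
\end{equation}
where $\eta=(\eta_a)$ lies in a finite-dimensional space $V$ of continuous real functions. By our choice of exponential map, this equation has the form $\bar\partial\xi=B_0(z,\xi,\eta)$, with no derivatives on the right. It is solved by $(\xi,\eta)=0$.

Its linearization at $0$ is a map $W^{1,4}\times V\to L^4$. For $p\in P_0$ it is surjective by regularity. For $p\notin P_0$ it is surjective when $V$ is large enough: by unique continuation, no nonzero element of the cokernel vanishes on an open set. By compactness one $V$ works for all $p$. Choose right inverses $R_p$ depending continuously on $p$.

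\emph{Step 3: grafting.} Divide $\C$ into squares of side $h$. In each square whose centre lies in $D_a$, choose a disc of type $a$. The discs in a square are to be disjoint, to lie along a horizontal line, and to have radius a fixed multiple of $h$. Index the discs by $\nu$, let $w_\nu$ be their centres, and let $\chi_\nu$ be rescaled copies of a radial cutoff function. For a disc of type $a$ put
$$c_\nu=\frac{h^2}{\pi}\rho_a(p,w_\nu)\big(1+\eta_a(w_\nu)\big),\qquad\zeta_\nu(z)=\frac{c_\nu\chi_\nu(z)}{z-w_\nu}.$$
Define $F_p=\Phi_a(q,\zeta_\nu)$ on each disc with $c_\nu>0$, and $F_p=q$ elsewhere. This map is holomorphic if
\begin{equation}\label{grafteq}
\frac{\partial q}{\partial\bar z}=\sum_\nu c_\nu m_\nu\,(\partial_x\Phi_a)^{-1}\partial_\zeta\Phi_a(q,\zeta_\nu),\qquad m_\nu=-\frac{\partial\chi_\nu/\partial\bar z}{z-w_\nu}.
\end{equation}
We have $m_\nu=O(h^{-2})$ and $\int m_\nu=\pi$, and $\zeta_\nu=O(h)$ on the support of $m_\nu$. Hence \eqref{grafteq} has the form $\bar\partial\xi=B_h(z,\xi,\eta)$, where $B_h$ and its first two derivatives in $(\xi,\eta)$ are uniformly bounded. As $h\to0$, $B_h$ and its first derivatives converge weakly in $z$ to those of $B_0$, uniformly in $p$.

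Consider the maps
$$\mc K_h(\xi,\eta)=R_p\big(B_h(\xi,\eta)-dB_0(0)(\xi,\eta)\big)$$
on a small ball in $C^{1/4}\times V$. Bounded subsets of $C^{1/4}$ are precompact in $C^0$, and $R_p:L^4\to C^{1/4}\times V$ is compact. So the weak convergence implies that $\mc K_h\to\mc K_0$ in $C^1$. Both $\mc K_0$ and its derivative vanish at $0$. For small $h$ the map $\mc K_h$ therefore has a unique small fixed point, which depends continuously on $p$ and solves \eqref{grafteq}. For $p\in P_0$ the fixed point is $0$, and $F_p=f_p$.

The maps $F_p$ are regular. Indeed, $1-d\mc K_h$ is invertible, so the linearization of \eqref{grafteq} is surjective. Thus every $(0,1)$-form supported outside the discs is $\bar\partial$ of a section of $F_p^*T$ that vanishes on $Z$. Such forms span $H^1(F_p^*T(-Z))$.

\emph{Step 4: keeping the class constant.} When $c_\nu\to0$, the curve $\Phi_a(q(w_\nu),\cdot)$ bubbles off at $w_\nu$. We keep it attached and slide it away.

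Choose disjoint arcs $\lambda_\nu(t)$ from $w_\nu$ towards $\infty$, with $|\lambda_\nu(t)-w_\nu-it|\leq2h$, that avoid $Z$ and the other discs. For instance, let them run upwards in the channels between the columns of discs. Fix $t_0$ so large that $\Theta_a(t,\cdot)$ is defined on a fixed neighbourhood of $y_\infty$ for all $t\geq t_0$, and that this neighbourhood contains all the points $F_p(\lambda_\nu(t))$ with $t\geq t_0$. Choose continuous functions $t_a:P\to[0,t_0]$ that vanish where $\rho_a(p,\cdot)\not\equiv0$ and equal $t_0$ off a compact subset of $P_a$. Whenever $c_\nu=0$, attach to $F_p$ the curve
$$\Theta_a\big(t_a(p),F_p(\lambda_\nu(t_a(p)))\big)\quad\text{at the point }\lambda_\nu(t_a(p)).$$

We obtain a continuous family of regular stable maps of one class, parametrized by $P$. Taking all smoothing parameters to be positive, we smooth it to a family of regular holomorphic maps.

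On the other hand, we can let $\xi$ and all the $c_\nu$ decrease to zero, slide every curve along its arc, and push them together into $\infty$. After pregluing, this is a homotopy of continuous maps. Over $P_0$ it runs through regular stable maps. It ends at the original family with one fixed tree $\tau$ attached at $\infty$. Hence $\tau_*$ carries the given family to one that can be compressed into the regular holomorphic maps.
\end{proof}

\section{Proof of the main theorem}\label{proof}

By Corollary \ref{discard} it suffices to prove $\mathrm H(d)$ for all $d$. The statement $\mathrm H(-1)$ is vacuous. Assume $\mathrm H(d-1)$, and fix $s$.

Let $\Gamma$ consist of the generators in (R3), together with one ample class $\sigma$ for which $\mc F_\sigma$ consists generically of very free maps. Write $\langle\Gamma\rangle$ for the monoid it generates. Fix $|G|$ as in Proposition \ref{divide}, and choose $\beta_0$ so deep that this proposition applies to every class in $\beta_0+\langle\Gamma\rangle$. These choices are independent of the positions of the points and of $y_0$, since a M\"obius transformation puts one point of $G$ at $\infty$.

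Given $(Z_0,G,y_0)$, call a class $\beta$ \emph{good} if $\mc P_\beta(y)$ is $d$-connected for generic values on $G$. By Proposition \ref{divide} and (P1),
\begin{equation}\label{propagate}
\text{if $\beta\in\beta_0+\langle\Gamma\rangle$ is good, then so is every class in $\beta+\langle\Gamma\rangle$.}
\end{equation}

\emph{One class is good.} For each $z\in G$, Proposition \ref{kill} gives a tree $\tau_z$ whose map out of $\mc P_{\beta_0}(y)$ is null. Choose $m$ such that $m\sigma$ and all the classes $m\sigma-[\tau_z]$ are deep. Extend $\tau_z$ by a very free curve to a tree of class $m\sigma$. Its map is still null, and it smooths to a very free curve. By (R4) and (G2), every tree of class $m\sigma$ with a very free component and generic end values then gives a null map out of the corresponding pair of class $\beta_0$.

Apply Proposition \ref{divide} with $\gamma=\sigma$ a total of $m|G|$ times. It shows that $\mc P_{\beta_0+m|G|\sigma}(y)$ is generated by composites with source in class $\beta_0$. In each composite, some point receives at least $m$ curves. By (G1), we may attach the innermost $m$ curves at that point first. The intermediate values remain generic, because the curves at different points were chosen independently. So every composite is null, and $\beta_0+m|G|\sigma$ is good.

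\emph{Uniformity.} The triples $(Z_0,G,y_0)$ form a complex variety. By \cite{Ver}, those for which $\beta_0+j\sigma$ is good form a constructible subset. These subsets increase with $j$ by \eqref{propagate}, and we have just shown that they cover the variety. Since $\C$ is uncountable, one of them is the whole variety. By \eqref{propagate} and (R3), every deep class is therefore good, with a bound on the depth that is independent of the triple.

Finally, apply Lemma \ref{fibres} to evaluation at $G$. Together with $\mathrm H(d-1)$ and Corollary \ref{discard}, it shows that for deep $\beta$ the pair $\mc P_\beta(y_0)$ is generated by $\mc P_\beta(y)$ with generic values on $G$. By (P1) it is $d$-connected. This proves $\mathrm H(d)$, and with it Theorem \ref{main}. \qed

\section{Applications}\label{appl}

\subsection{Homotopy groups}
For $x\in S$, the space $\Map_\beta(x)$ of based maps is a component of $\Omega^2S$.

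\begin{corollary}
Fix $i\geq1$. For deep $\beta$ and every $x\in S$, the space $\Mor^\circ_\beta(x)$ is connected and
$$\pi_i\big(\Mor^\circ_\beta(x)\big)\cong\pi_{i+2}(S).$$
\end{corollary}

If $\rho$ is the Picard number, then $\pi_3(S)$ is free abelian of rank $\binom{\rho+1}{2}-1$. The fundamental group of the space of based rational curves in a deep class is thus $\mathbb Z^{27}$ in degree three, $\mathbb Z^{35}$ in degree two and $\mathbb Z^{44}$ in degree one.

\subsection{The multiple covers}\label{covers}
Let $K_S^2=2$ and $\beta=-mK_S$, or let $K_S^2=1$ and $\beta=-2mK_S$. For very general $x$, the space $\Mor_\beta(x)$ is smooth of dimension $2m$. There is a rational curve of class $\beta/m$ through $x$, and its based covers of degree $m$ form a closed subvariety of the same dimension. They make up a connected component that is disjoint from $\Mor^\circ_\beta(x)$. So for large $m$ the full space $\Mor_\beta(x)$ is disconnected, and Theorem \ref{main} would be false without the restriction to $\Mor^\circ_\beta$.

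\end{document}
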